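\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hb}{\operatorname{H}_b}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}

\title{Bounded Cohomology of Groups acting on Surfaces}
\author{Claude}
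\date{Autonomous unpublished manuscript}
\subtitle{Independence of Regularity and the Failure of Bott Vanishing}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of $C^r$-diffeomorphisms of a closed surface has the same bounded cohomology as its group of homeomorphisms, in every degree and for all $1\leq r\leq\infty$. This answers a question of Bowden in the negative: there is no Bott vanishing theorem in bounded cohomology. The bounded Miller--Morita--Mumford classes $\kappa_3,\kappa_5,\dots$ are non-zero on the smooth diffeomorphism group of a surface of large genus, although the corresponding ordinary classes vanish. It also follows that no non-zero real cohomology class of positive degree of the identity component is bounded, in genus at least two.

Neither side of the isomorphism is computed. Instead we show that the group of sequences converging uniformly to the identity is boundedly acyclic. For this we let it act on generic tuples of fat points, following Andritsch's treatment of the Cantor set, and then on a poset of fat slicings.
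\end{abstract}

\tableofcontents

\section{Introduction}

We first recall how the cohomology of a transformation group depends on regularity, and what is known about this for bounded cohomology. All groups are regarded as discrete and all coefficients are real.

\subsection{Motivation and Earlier Results}

\subsubsection{Regularity and Bott Vanishing}

Let $\Sigma_g$ be the closed oriented surface of genus $g\geq2$ and $\Mod_g$ its mapping class group. Thurston showed that the homology of the homeomorphism group of a closed manifold is that of its topological classifying space. Since the identity component $\Homeo_0(\Sigma_g)$ is contractible \cite{Hamstrom}, this gives the following.

\begin{theorem}[Thurston \cite{Thurston}, McDuff \cite{McDuff}]\label{thm:Thurston}
For $g\geq 2$ the group $\Homeo_0(\Sigma_g)$ is acyclic, and the projection $\Homeo_+(\Sigma_g)\to\Mod_g$ induces an isomorphism in cohomology.
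\end{theorem}

In degrees at most $(2g-2)/3$, the ring $\HH^\bullet(\Mod_g)$ is the polynomial ring on the Miller--Morita--Mumford classes $\kappa_i\in\HH^{2i}(\Mod_g)$ \cite{MW,RW}. All of these classes therefore survive on $\Homeo_+(\Sigma_g)$. For diffeomorphisms Bott's vanishing theorem leads to a different answer.

\begin{theorem}[Morita \cite{Morita87}]\label{thm:Morita}
For $r\geq2$ and $i\geq3$ the pullback of $\kappa_i$ to $\Diff^r_+(\Sigma_g)$ is zero.
\end{theorem}

For odd $i$ the class $\kappa_i$ comes from the symplectic group, so by a theorem of Gromov it is the image of a bounded class $\kappa_i^b\in\Hb^{2i}(\Mod_g)$ \cite{Gromov,Morita88}. This prompted the following problem.

\begin{question}[Bowden {\cite[Question 3.3]{NY}}]\label{q:Bowden}
Is there a Bott vanishing theorem in bounded cohomology? Concretely, are the Miller--Morita--Mumford classes $\kappa_i$ with $i>2$ also zero in the bounded cohomology of the diffeomorphism group of $\Sigma_g$?
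\end{question}

\subsubsection{Regularity in Bounded Cohomology}

Homeomorphisms and diffeomorphisms are known to have the same bounded cohomology for the circle and the closed $2$-disc, by Monod and Nariman \cite{MN}. The same is known for Euclidean spaces and the closed annulus, by Fournier-Facio, Monod and Nariman \cite{FMN}. In each case both sides are computed, and the result is either zero or a polynomial ring on bounded Euler classes.

For closed surfaces no such computation is available. In positive genus, already $\Hb^2(\Diff_0(\Sigma_g))$ is infinite dimensional, by Bowden, Hensel and Webb \cite{BHW}. Their paper also contains the closest earlier result to ours: following an argument of Kotschick, they show that homogeneous quasimorphisms on $\Diff_0(\Sigma_g)$ are $C^0$-continuous and extend to $\Homeo_0(\Sigma_g)$. This concerns degree two, whereas Question~\ref{q:Bowden} begins in degree six.

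\subsection{Present work}

\subsubsection{Diffeomorphisms of Surfaces}

Our main result compares the two regularities in all degrees.

\begin{theorem}\label{INT:main}
Let $\Sigma$ be a closed connected smooth surface, $H\leq\Homeo(\Sigma)$ an open subgroup and $1\leq r\leq\infty$. For every $n\geq 0$ the restriction
\[ \Hb^n(H)\longrightarrow\Hb^n\bigl(H\cap\Diff^r(\Sigma)\bigr) \]
is an isomorphism, and it is bi-Lipschitz for the canonical seminorms.
\end{theorem}

The theorem applies to the full groups, to the orientation preserving groups and to the identity components. It settles Question~\ref{q:Bowden}.

\begin{corollary}\label{INT:Bott}
Let $g\geq2$ and $1\leq r\leq\infty$. If $\alpha\in\Hb^n(\Mod_g)$ has non-zero image in $\HH^n(\Mod_g)$, then its pullback to $\Diff^r_+(\Sigma_g)$ has positive seminorm.

In particular, for odd $i$ and $g\geq 3i+1$ the class $\kappa_i^b$ is non-zero in $\Hb^{2i}(\Diff^r_+(\Sigma_g))$. Moreover, the classes $\kappa_1^b,\kappa_3^b,\kappa_5^b,\dots$ satisfy no polynomial relation there in degrees at most $(2g-2)/3$.
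\end{corollary}

Whether $\kappa_i$ is bounded on $\Mod_g$ for even $i$ is a separate problem, which we do not address. The first statement of the corollary applies to any bounded representative it may have.

Conversely, the cohomology classes which are special to diffeomorphisms admit no Milnor--Wood inequality.

\begin{corollary}\label{INT:unbounded}
Let $g\geq2$ and $1\leq r\leq\infty$. Every class in $\HH^\bullet(\Diff^r_+(\Sigma_g))$ which has a bounded representative is pulled back from $\Mod_g$. For the identity component $\Diff^r_0(\Sigma_g)$, the comparison map is zero in all positive degrees.
\end{corollary}

\subsubsection{Null Sequences}

For a group $G$ of homeomorphisms of a closed manifold, let $\cN(G)$ be the group of sequences in $G$ which converge uniformly to the identity, where eventually equal sequences are identified. The results above rest on the following vanishing theorem.

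\begin{theorem}\label{INT:null}
Let $G=\Homeo(M)$ for a closed connected smooth manifold $M$ of positive dimension, or let $G=\Diff^r(\Sigma)$ for a closed connected smooth surface $\Sigma$ and $1\leq r\leq\infty$. Then $\cN(G)$ is boundedly acyclic.
\end{theorem}

Informally, bounded cohomology does not notice infinitesimal errors, and a homeomorphism of a surface is smooth up to such an error. The theorem also yields a continuity statement in every degree, Corollary~\ref{cor:continuity}.

The strategy is the one by which Andritsch \cite{Andritsch}, adapting \cite{MN}, proved that the homeomorphism group of the Cantor set and Thompson's group $V$ are boundedly acyclic. One replaces points by germs, called fat points, and considers tuples in general position. These form a boundedly acyclic complex, the action on it has few orbits, and the stabilizers are boundedly acyclic because their supports can be displaced.

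Two difficulties arise in our situation. A null sequence can only displace sets which become thin, so the stabilizers of fat points require a second resolution, by germs along increasingly dense families of hypersurfaces. Moreover, two such families are in general not disjoint. They only become so after most of their members have been discarded. The way in which we exploit this is the $\mathbf{W}$-property of \cite{FMN}. The passage to elements infinitesimally close to the identity is in the spirit of Suslin's work on the homology of Lie groups made discrete \cite{Suslin}.

\subsection{Organisation}

Section~\ref{sec:bc} collects the criteria for bounded acyclicity that we need. In Section~\ref{sec:null} we prove Theorem~\ref{INT:null}. Section~\ref{sec:surfaces} deduces Theorem~\ref{INT:main} and its corollaries, and Section~\ref{sec:outlook} lists some remaining questions.

\subsection{Notations and Conventions}

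The letter $M$ denotes a closed connected smooth manifold of positive dimension, equipped with a Riemannian distance $d$, and $\Sigma$ denotes such a manifold of dimension two. The support $\supp(g)$ of a homeomorphism is the closure of the set of points it moves. We write
\[ |g|:=\sup_{x\in M}d(gx,x), \]
so that $|gh|\leq|g|+|h|$ and $|g^{-1}|=|g|$. Convergence, density and openness in $\Homeo(M)$ refer to the uniform topology. Two maps agree \emph{near} a set if they agree on a neighbourhood of it.

\section{Bounded cohomology}\label{sec:bc}

The bounded cohomology $\Hb^\bullet(\Gamma)$ of a group $\Gamma$ is the cohomology of the complex $\ell^\infty(\Gamma^{\bullet+1})^\Gamma$. The supremum norm induces the canonical seminorm, and forgetting boundedness gives the comparison map $\Hb^\bullet(\Gamma)\to\HH^\bullet(\Gamma)$. The group is \emph{boundedly acyclic} if $\Hb^n(\Gamma)=0$ for all $n\geq1$.

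\subsection{Boundedly Acyclic Groups}

\begin{definition}[uniform bounded acyclicity]
A family of groups is \emph{uniformly boundedly acyclic} if for every $n\geq1$ there is a constant $C_n$ such that each bounded $n$-cocycle $c$ on each member has a primitive of norm at most $C_n\|c\|$.
\end{definition}

By the open mapping theorem, a single boundedly acyclic group admits such constants.

\begin{definition}[commuting conjugates]
A group $\Gamma$ has \emph{commuting $\ZZ$-conjugates} if for every finitely generated subgroup $A\leq\Gamma$ there is $t\in\Gamma$ such that $A$ commutes with $t^pAt^{-p}$ for all $p\geq1$.
\end{definition}

The next result generalizes the criterion of Monod \cite{Monod} which is used in \cite{Andritsch}.

\begin{theorem}[{\cite[Theorem 1.3]{CFLM}}]\label{thm:ccc}
A group with commuting $\ZZ$-conjugates is boundedly acyclic.
\end{theorem}

\begin{corollary}\label{cor:uniform}
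Any family $(\Gamma_i)_{i\in I}$ of groups with commuting $\ZZ$-conjugates is uniformly boundedly acyclic.
\end{corollary}
\begin{proof}
The direct sum $\Gamma=\bigoplus_i\Gamma_i$ has commuting $\ZZ$-conjugates, so it admits constants $C_n$. Given a bounded cocycle on $\Gamma_i$, pull it back along the projection $\Gamma\to\Gamma_i$, choose a primitive and restrict this primitive to $\Gamma_i$. Hence the same constants work for $\Gamma_i$.
\end{proof}

\begin{theorem}[{\cite[Theorem 4.1.1]{MR}}]\label{thm:kernel}
A surjective homomorphism with boundedly acyclic kernel induces an isomorphism in bounded cohomology in all degrees.
\end{theorem}

\subsection{Bounded Cohomology via Semi-simplicial Sets}

A semi-simplicial set $X_\bullet$ is \emph{boundedly acyclic} if the complex
\[ 0\to\RR\to\ell^\infty(X_0)\to\ell^\infty(X_1)\to\cdots \]
is exact. The following criterion is standard, see \cite{MN,MR}. As our actions have infinitely many orbits, we include the argument.

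\begin{proposition}\label{prop:criterion}
Let $\Gamma$ act on a semi-simplicial set $X_\bullet$ and suppose that
\begin{enumerate}[label=(\roman*),nosep]
\item $X_\bullet$ is boundedly acyclic,
\item the semi-simplicial set of orbits $\Gamma\backslash X_\bullet$ is boundedly acyclic, and
\item for every $p$ the stabilizers of $p$-simplices are uniformly boundedly acyclic.
\end{enumerate}
Then $\Gamma$ is boundedly acyclic.
\end{proposition}
\begin{proof}
Consider the double complex $\ell^\infty(\Gamma^{q+1}\times X_p)^\Gamma$. For fixed $q$ it is isomorphic to $\ell^\infty(\Gamma^q\times X_\bullet)$. By (i) and the open mapping theorem, its cohomology is concentrated in degree $p=0$, where it equals $\ell^\infty(\Gamma^{q+1})^\Gamma$. So the total complex computes $\Hb^\bullet(\Gamma)$.

For fixed $p$ the double complex is the $\ell^\infty$-product of the complexes $\ell^\infty(\Gamma^{\bullet+1})^{\Gamma_x}$, where $x$ runs through representatives of the orbits in $X_p$. A $\Gamma_x$-equivariant retraction of sets $\Gamma\to\Gamma_x$ makes each factor homotopy equivalent to the standard complex of $\Gamma_x$. The norms of the maps and homotopies involved are bounded in terms of the degree alone. By (iii), the cohomology is thus concentrated in degree $q=0$, where it equals $\ell^\infty(\Gamma\backslash X_p)$. Now (ii) finishes the proof.
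\end{proof}

\subsection{Generic Relations and Posets}

A symmetric relation $\perp$ on a set $X$ is \emph{generic} if for every finite subset of $X$ some element is related to all of its members. We denote by $X^\perp_p$ the set of $(p+1)$-tuples of pairwise related elements. Omitting entries makes $X^\perp_\bullet$ a semi-simplicial set.

\begin{proposition}[\cite{MN,Andritsch}]\label{prop:generic}
If $\perp$ is generic, then $X^\perp_\bullet$ is boundedly acyclic.
\end{proposition}

The \emph{nerve} of a poset has the chains $x_0\leq\dots\leq x_p$ as its $p$-simplices. We will use the following variant of the $\mathbf{W}$-property from \cite{FMN}.

\begin{lemma}\label{lem:poset}
Let $P$ be a non-empty poset. Suppose that for every finite subset $Q\subseteq P$ there are an order preserving map $\varphi:Q\to P$ and an element $y\in P$ with
\[ \varphi(x)\leq x\quad\text{and}\quad\varphi(x)\leq y\qquad\text{for all }x\in Q. \]
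Then the nerve of $P$ is boundedly acyclic. In particular, this holds if $P$ is directed.
\end{lemma}
\begin{proof}
The nerve is connected, which gives exactness in degree zero. Let $c$ be a bounded $p$-cocycle with $p\geq1$, and let $Q$ be finite. For order preserving maps $f\leq f'$ from $Q$ to $P$, the prism operator
\[ (x_0,\dots,x_{m})\longmapsto\sum_{i=0}^{m}(-1)^i(fx_0,\dots,fx_i,f'x_i,\dots,f'x_m) \]
is a chain homotopy between $f$ and $f'$. We apply this to compare $\varphi$ with the inclusion and with the constant map $y$. It follows that on the nerve of $Q$ the cocycle $c$ differs from the constant $c(y,\dots,y)$ by the coboundary of a cochain of norm at most $2p\|c\|$.

For odd $p$ this constant is zero by the cocycle identity. For even $p$ it is the coboundary of the same constant in degree $p-1$. So $c$ has a primitive $b_Q$ on the nerve of $Q$ with $\|b_Q\|\leq(2p+1)\|c\|$. Choose an ultrafilter on the set of finite subsets of $P$ which contains $\{Q\mid Q\supseteq Q_0\}$ for every finite $Q_0$. The pointwise ultralimit of the $b_Q$ is a bounded primitive of $c$.

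If $P$ is directed, take for $\varphi$ the inclusion and for $y$ an upper bound of $Q$.
\end{proof}

\section{Null Sequences of Homeomorphisms}\label{sec:null}

This section is devoted to Theorem~\ref{INT:null}. The proof uses a single topological property of the groups in question, which we isolate first.

\subsection{Cutting off Small Homeomorphisms}

\begin{definition}[admissible group]\label{def:admissible}
A group $G$ with $\Diff^\infty(M)\leq G\leq\Homeo(M)$ is \emph{admissible} if the following holds. Let $Z\subseteq V$ and $Y\subseteq W$ be subsets of $M$, where $Z,Y$ are compact and $V,W$ are open, and let $\delta>0$. Then there is $\varepsilon>0$ such that for every $g\in G$ with $|g|<\varepsilon$ and $g|_W=\id$ there is $g'\in G$ with
\[ |g'|<\delta,\qquad g'=g\text{ near }Z,\qquad\supp(g')\subseteq V,\qquad g'|_Y=\id. \]
We call $g'$ a \emph{cut-off} of $g$.
\end{definition}

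No uniformity is required: the number $\varepsilon$ may depend on all four sets.

\begin{lemma}\label{lem:homeo-admissible}
The group $\Homeo(M)$ is admissible.
\end{lemma}
\begin{proof}
Choose a compact neighbourhood $C$ of $Z$ and an open set $O\supseteq C$ with $\overline O\subseteq V$. The deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK} states the following. An embedding $O\to M$ which is close enough to the inclusion can be deformed, through embeddings as close to the inclusion as we wish, into one which is the identity on $C$. The deformation is stationary outside a fixed compact subset of $O$. If the embedding is the identity on $O\cap W$, then the deformation can be taken to be the identity on $O\cap Y$.

Apply this to $g|_O$ and extend the result by $g$. We obtain a homeomorphism $g''$ of $M$ which is the identity on $C\cup Y$ and agrees with $g$ outside $O$. For small $\varepsilon$ we have $|g''|<\delta/2$, $|g|<\delta/2$ and $g(\overline O)\subseteq V$. Then $g':=g\circ(g'')^{-1}$ is a cut-off of $g$.
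\end{proof}

To pass to diffeomorphisms we need the classical smoothing theorem for surfaces in its relative form. This is the only place where the dimension matters.

\begin{lemma}\label{lem:smoothing}
Let $f\in\Homeo(\Sigma)$ be a $C^r$-diffeomorphism near a closed set $A$. Then $f$ is a uniform limit of $C^r$-diffeomorphisms which agree with $f$ near $A$. In particular, $\Diff^r(\Sigma)$ is dense in $\Homeo(\Sigma)$.
\end{lemma}
\begin{proof}
Choose a compact smooth subsurface $A'$ which contains $A$ in its interior and near which $f$ is a $C^r$-diffeomorphism. After a $C^1$-small change away from $A$, we may assume that $f$ is $C^\infty$ near $\partial A'$ \cite[Chapter 2]{Hirsch}. Take a fine triangulation of the rest of $\Sigma$. It describes $\Sigma$ as a neighbourhood of $A'$ with handles of small diameter attached.

By the handle smoothing theorem \cite{Hatcher}, an embedding of a handle into a smooth surface which is smooth near the attaching region can be made smooth near the core. This is achieved by an isotopy which is supported in the handle and stationary near the attaching region. We apply it to the handles of index $0$, $1$ and $2$ in turn. Each of the three stages changes the map on disjoint sets of small diameter. So the resulting diffeomorphism is as close to $f$ as we wish.
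\end{proof}

\begin{corollary}\label{cor:diff-admissible}
The group $\Diff^r(\Sigma)$ is admissible for all $1\leq r\leq\infty$.
\end{corollary}
\begin{proof}
Choose a compact neighbourhood $Y'\subseteq W$ of $Y$. Lemma~\ref{lem:homeo-admissible}, applied with $Y'$ and $\delta/2$, gives a topological cut-off of a small $g\in\Diff^r(\Sigma)$. It agrees with $g$ near $Z$ and with the identity near $Y\cup(\Sigma\setminus V)$. Now use Lemma~\ref{lem:smoothing} with $A=Z\cup Y\cup(\Sigma\setminus V)$.
\end{proof}

For the rest of this section $G\leq\Homeo(M)$ is an admissible group.

\begin{definition}[null sequences]
Let $\cN=\cN(G)$ be the group of sequences $g=(g_k)_{k\geq1}$ in $G$ with $|g_k|\to0$, where two sequences are identified if they agree for all large $k$. For an open set $U\subseteq M$, let $\cN_U\leq\cN$ consist of those $g$ for which there is a compact set $L\subseteq U$ with $\supp(g_k)\subseteq L$ for all large $k$.
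\end{definition}

\subsection{Bounded Cohomology of Subgroups of $\cN$}

In this subsection we fix an open set $U\subseteq M$ together with a smooth function $h:U\to(0,1)$ without critical points. Our aim is to show that $\cN_U$ is boundedly acyclic.

\subsubsection{Bounded Acyclicity of Stabilizer Subgroups}

\begin{definition}[slicing]
A \emph{slicing} is a sequence $\Lambda=(\Lambda_k)_{k\geq1}$ of finite subsets of $(0,1)$ such that the maximal length of a component of $(0,1)\setminus\Lambda_k$ tends to zero. We call these components the \emph{gaps} of $\Lambda_k$. Eventually equal slicings are identified, and we write $\Lambda\leq\Lambda'$ if $\Lambda_k\subseteq\Lambda'_k$ for all large $k$. Finally, we set
\[ K_\Lambda:=\{g\in\cN_U\mid g_k=\id\text{ near }h^{-1}(\Lambda_k)\text{ for all large }k\}. \]
\end{definition}

The neighbourhood of $h^{-1}(\Lambda_k)$ is allowed to depend on $k$. The poset $\cS$ of slicings is directed, since the termwise union of two slicings is a slicing. If $\Lambda\leq\Lambda'$, then $K_{\Lambda'}\leq K_\Lambda$.

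\begin{lemma}\label{lem:stabilizer}
For every slicing $\Lambda$ the group $K_\Lambda$ has commuting $\ZZ$-conjugates.
\end{lemma}
\begin{proof}
Let $A\leq K_\Lambda$ be generated by $g^1,\dots,g^m$ and put $S_k:=\bigcup_j\supp(g^j_k)$. There is a compact set $L\subseteq U$ such that $S_k$ is a compact subset of $L\setminus h^{-1}(\Lambda_k)$ for all large $k$.

Choose a compact neighbourhood $L'\subseteq U$ of $L$. Multiplying $\nabla h/\|\nabla h\|^2$ by a bump function, we obtain a smooth vector field $\xi$ with compact support in $U$ such that $dh(\xi)\geq0$ on $U$ and $dh(\xi)=1$ on $L'$.

For each gap $J$ of $\Lambda_k$ which meets $h(S_k)$, let $[a_J,b_J]\subseteq J$ be the convex hull of the compact set $h(S_k)\cap J$. Choose a smooth function $\chi_k:(0,1)\to[0,1]$ which vanishes near $\Lambda_k$ and equals $1$ near every $[a_J,b_J]$. Let $T_k$ be twice the maximal length of a gap, and let $t_k$ be the time-$T_k$ map of the flow of $(\chi_k\circ h)\,\xi$.

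The diffeomorphism $t_k$ is supported in $\supp(\xi)$ and is the identity near $h^{-1}(\Lambda_k)$. Moreover $|t_k|\leq T_k\sup\|\xi\|\to0$. Hence $t:=(t_k)$ lies in $K_\Lambda$.

For large $k$, flow lines starting in $L$ stay in $L'$ up to time $T_k$. Take $x\in S_k$ with $h(x)\in J$. Along its flow line, $h$ grows with unit speed until it exceeds $b_J$, and this happens before time $T_k$. From then on $h$ does not decrease, and it cannot leave $J$. Therefore
\[ h(t_k^p(x))\in J\cap(b_J,1)\qquad\text{for all }p\geq1. \]
This interval is disjoint from $h(S_k)$, so $t_k^p(S_k)\cap S_k=\emptyset$. Homeomorphisms with disjoint supports commute, and thus $A$ commutes with $t^pAt^{-p}$.
\end{proof}

\subsubsection{Fat Slicings}

\begin{definition}[fat slicing]
A \emph{fat slicing} is a pair $(\Lambda,gK_\Lambda)$ with $\Lambda\in\cS$ and $g\in\cN_U$. We order the set $\widetilde\cS$ of fat slicings by
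\[ (\Lambda,gK_\Lambda)\leq(\Lambda',g'K_{\Lambda'})\quad:\Longleftrightarrow\quad\Lambda\leq\Lambda'\text{ and }gK_\Lambda=g'K_\Lambda. \]
\end{definition}

Note that $gK_\Lambda=g'K_\Lambda$ holds exactly if $g_k=g'_k$ near $h^{-1}(\Lambda_k)$ for all large $k$. So a fat slicing records the germs of a null sequence along the slices, and the order is given by restriction of germs. The group $\cN_U$ acts on the poset $\widetilde\cS$ by left multiplication.

\subsubsection{General Position after Thinning}

Finitely many fat slicings need not have a common upper bound. The next lemma shows that they do once enough slices have been removed.

\begin{lemma}\label{lem:thinning}
Let $\Lambda^1,\dots,\Lambda^m\in\cS$ and $g^1,\dots,g^m\in\cN_U$. Then there are slicings $\Theta^i\leq\Lambda^i$ and a single element $g\in\cN_U$ such that $gK_{\Theta^i}=g^iK_{\Theta^i}$ for all $1\leq i\leq m$.
\end{lemma}
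\begin{proof}
Let $L\subseteq U$ be a compact set containing $\supp(g^i_k)$ for all $i$ and all large $k$, and let $L'\subseteq U$ be a compact neighbourhood of $L$. Put
\[ Y:=M\setminus\operatorname{int}(L'),\qquad W:=M\setminus L. \]

Fix $N\geq1$. In each of the intervals $(\frac{j-1}{N},\frac jN)$, where $1\leq j\leq N$, choose $m$ pairwise disjoint closed intervals of positive length, numbered from $1$ to $m$. Let $J_{N,i}$ be the union of the $N$ intervals with number $i$. The sets
\[ Z_{N,i}:=L'\cap h^{-1}(J_{N,i}),\qquad 1\leq i\leq m, \]
are compact and pairwise disjoint, so they have pairwise disjoint open neighbourhoods $V_{N,i}$. Choose $\varepsilon_N>0$ as in Definition~\ref{def:admissible} for $\delta=1/N$, simultaneously for the $m$ quadruples $(Z_{N,i},V_{N,i},Y,W)$.

For fixed $N$, all sufficiently large $k$ satisfy the following for every $i$:
\begin{enumerate}[label=(\alph*),nosep]
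\item $|g^i_k|<\varepsilon_N$;
\item $\Lambda^i_k$ meets each of the $N$ components of $J_{N,i}$.
\end{enumerate}
Hence there is a sequence $N(k)\to\infty$ such that (a) and (b) hold with $N=N(k)$ for all large $k$. We define
\[ \Theta^i_k:=\Lambda^i_k\cap J_{N(k),i}. \]
By (b), the gaps of $\Theta^i_k$ have length at most $2/N(k)$. So $\Theta^i$ is a slicing, and $\Theta^i\leq\Lambda^i$.

By (a), each $g^i_k$ has a cut-off $f^i_k\in G$. It is supported in $V_{N(k),i}\cap L'$, agrees with $g^i_k$ near $Z_{N(k),i}$, and satisfies $|f^i_k|<1/N(k)$. Let $g_k:=f^1_k\cdots f^m_k$. The factors have disjoint supports, so $|g_k|<1/N(k)$ and $\supp(g_k)\subseteq L'$. Thus $g:=(g_k)$ belongs to $\cN_U$.

Finally, $g_k$ agrees with $g^i_k$ near $Z_{N(k),i}$, and both maps are the identity on the open set $M\setminus L'$. These two sets cover $h^{-1}(\Theta^i_k)$, which proves $gK_{\Theta^i}=g^iK_{\Theta^i}$.
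\end{proof}

\begin{corollary}\label{cor:poset}
The nerve of $\widetilde\cS$ is boundedly acyclic.
\end{corollary}
\begin{proof}
Let $Q=\{x_1,\dots,x_m\}\subseteq\widetilde\cS$, where $x_i=(\Lambda^i,g^iK_{\Lambda^i})$, and choose $\Theta^i$ and $g$ by Lemma~\ref{lem:thinning}. For a non-empty set $I\subseteq\{1,\dots,m\}$ put
\[ \Theta^I:=\bigcup_{i\in I}\Theta^i,\qquad y_I:=(\Theta^I,gK_{\Theta^I}). \]
Define $y:=y_{\{1,\dots,m\}}$ and $\varphi(x_j):=y_{I(j)}$, where $I(j):=\{i\mid x_i\leq x_j\}$. Then $\varphi$ is order preserving and $\varphi(x_j)\leq y$.

It remains to see that $\varphi(x_j)\leq x_j$. For $i\in I(j)$ we have $\Theta^i\leq\Lambda^i\leq\Lambda^j$. For large $k$, the map $g^j_k$ agrees with $g^i_k$ near $h^{-1}(\Lambda^i_k)$, and hence with $g_k$ near $h^{-1}(\Theta^i_k)$. Taking the union over $i\in I(j)$ gives $\varphi(x_j)\leq x_j$. So Lemma~\ref{lem:poset} applies.
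\end{proof}

\begin{proposition}\label{prop:open}
If the open set $U\subseteq M$ carries a smooth function without critical points, then $\cN_U$ is boundedly acyclic.
\end{proposition}
\begin{proof}
After composing with a diffeomorphism $\RR\to(0,1)$, we are in the setting of this subsection. We apply Proposition~\ref{prop:criterion} to the action of $\cN_U$ on the nerve of $\widetilde\cS$. Condition (i) is Corollary~\ref{cor:poset}.

A $p$-simplex of the nerve is the same as a chain $\Lambda^0\leq\dots\leq\Lambda^p$ in $\cS$ together with a coset $gK_{\Lambda^p}$. Therefore the orbits form the nerve of the directed poset $\cS$, and (ii) follows from Lemma~\ref{lem:poset}. The stabilizer of the simplex is $gK_{\Lambda^p}g^{-1}$. Hence (iii) follows from Lemma~\ref{lem:stabilizer} and Corollary~\ref{cor:uniform}.
\end{proof}

\subsection{Bounded Cohomology of $\cN$}

On $M$ itself every function has critical points. Fat points allow us to remove them.

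\subsubsection{Generic Relation on Fat Points}

\begin{definition}[fat point]
A \emph{fat point} with \emph{core} $x\in M$ is a pair $(x,g\,\cN_{M\setminus\{x\}})$ with $g\in\cN$. We denote the set of fat points by $\cF$, and we write $\perp$ for the relation of having distinct cores.
\end{definition}

Two null sequences define the same fat point with core $x$ if and only if they eventually agree on a fixed neighbourhood of $x$. The relation $\perp$ is generic because $M$ is infinite. The group $\cN$ acts on $\cF$ by left multiplication. This action does not change cores, so it preserves $\perp$.

\subsubsection{Transitivity of the $\cN$-action}

\begin{lemma}\label{lem:transitive}
Let $x_0,\dots,x_p\in M$ be distinct points. Then $\cN$ acts transitively on the tuples in $\cF^\perp_p$ with cores $(x_0,\dots,x_p)$. The stabilizers are conjugate to $\cN_{M\setminus\{x_0,\dots,x_p\}}$.
\end{lemma}
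\begin{proof}
Let such a tuple be represented by $g^0,\dots,g^p\in\cN$. Choose pairwise disjoint open sets $V_i$ and compact neighbourhoods $Z_i\subseteq V_i$ of $x_i$. We use Definition~\ref{def:admissible} with $Y=W=\emptyset$, letting $\delta$ tend to zero slowly. This gives null sequences $f^i$ such that $\supp(f^i_k)\subseteq V_i$ and $f^i_k=g^i_k$ on $Z_i$ for all large $k$.

The product $f^0\cdots f^p$ maps the tuple represented by $(\id,\dots,\id)$ to the given one. The stabilizer of the former tuple is $\bigcap_i\cN_{M\setminus\{x_i\}}=\cN_{M\setminus\{x_0,\dots,x_p\}}$.
\end{proof}

\begin{lemma}\label{lem:punctured}
For every $p\geq0$ the groups $\cN_{M\setminus F}$, where $F\subseteq M$ has $p+1$ elements, are uniformly boundedly acyclic.
\end{lemma}
\begin{proof}
Pick a Morse function on $M$ and a smooth closed ball $B\subseteq M$ containing its critical points. For $x\in F$ the manifold $M\setminus\{x\}$ is diffeomorphic to $M\setminus B$. So its open subset $M\setminus F$ carries a smooth function without critical points, and $\cN_{M\setminus F}$ is boundedly acyclic by Proposition~\ref{prop:open}.

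Any two subsets of $M$ with $p+1$ elements differ by a smooth diffeomorphism. Conjugation by it shows that the groups in question are pairwise isomorphic, which gives the uniformity.
\end{proof}

We can now assemble the pieces.

\begin{theorem}[Theorem~\ref{INT:null}]\label{thm:null}
If $G$ is admissible, then $\cN(G)$ is boundedly acyclic. This applies to $\Homeo(M)$ and to $\Diff^r(\Sigma)$ for $1\leq r\leq\infty$.
\end{theorem}
\begin{proof}
Consider the action of $\cN$ on $\cF^\perp_\bullet$. This semi-simplicial set is boundedly acyclic by Proposition~\ref{prop:generic}. By Lemma~\ref{lem:transitive}, the orbits form the semi-simplicial set $M^{\neq}_\bullet$ of tuples of distinct points. The relation $\neq$ on $M$ is generic as well, so Proposition~\ref{prop:generic} applies once more. The stabilizers are covered by Lemmas~\ref{lem:transitive} and~\ref{lem:punctured}. Hence $\cN$ is boundedly acyclic by Proposition~\ref{prop:criterion}.

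The second statement follows from Lemma~\ref{lem:homeo-admissible} and Corollary~\ref{cor:diff-admissible}.
\end{proof}

\section{Diffeomorphisms of Surfaces}\label{sec:surfaces}

\subsection{Convergent Sequences}

Let $H\leq\Homeo(M)$ be an open subgroup and let $G$ be an admissible group which is dense in $\Homeo(M)$. Then $D:=G\cap H$ is dense in $H$. The case $D=H$ is included, by taking $G=\Homeo(M)$.

\begin{definition}[convergent sequences]
We denote by $\cC(D)$ the group of sequences in $D$ which converge in $H$, where eventually equal sequences are identified. Taking limits and forming constant sequences define homomorphisms
\[ \lambda_D:\cC(D)\to H,\qquad\Delta_D:D\to\cC(D). \]
\end{definition}

The composition $\lambda_D\circ\Delta_D$ is the inclusion $\iota:D\to H$.

\begin{lemma}\label{lem:limit}
The map $\lambda_D^*:\Hb^n(H)\to\Hb^n(\cC(D))$ is an isomorphism for all $n\geq 0$.
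\end{lemma}
\begin{proof}
By density, $\lambda_D$ is surjective. Since $H$ is open, every null sequence in $G$ eventually lies in $D$, so the kernel of $\lambda_D$ is $\cN(G)$. The claim now follows from Theorems~\ref{thm:null} and~\ref{thm:kernel}.
\end{proof}

There is a second way to obtain classes on $\cC(D)$. Fix a non-principal ultrafilter $\omega$ on the positive integers. For a bounded invariant cochain $c$ on $D$ we set
\[ (\Phi_Dc)(g^0,\dots,g^n):=\lim_{k\to\omega}c(g^0_k,\dots,g^n_k). \]
This is a bounded invariant cochain on $\cC(D)$, and $\Phi_D$ commutes with the differentials. We denote the induced map in bounded cohomology by $\Phi_D$ too. Evaluating on constant sequences shows that
\begin{equation}\label{eq:section}
\Delta_D^*\circ\Phi_D=\id.
\end{equation}

\begin{proposition}\label{prop:compare}
We have $\Phi_D\circ\iota^*=\lambda_D^*$ as maps $\Hb^n(H)\to\Hb^n(\cC(D))$.
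\end{proposition}
\begin{proof}
First let $D=H$. Then $\Delta_H^*\circ\lambda_H^*=\id$, so $\Delta_H^*$ is the inverse of the isomorphism $\lambda_H^*$ from Lemma~\ref{lem:limit}. By \eqref{eq:section} this forces $\Phi_H=\lambda_H^*$.

In general, let $j:\cC(D)\to\cC(H)$ be the inclusion. We have $\Phi_D\circ\iota^*=j^*\circ\Phi_H$ already on cochains, and $\lambda_H\circ j=\lambda_D$. Hence
\[ \Phi_D\circ\iota^*=j^*\circ\Phi_H=j^*\circ\lambda_H^*=\lambda_D^*.\qedhere \]
\end{proof}

The case $D=H$ is a form of automatic continuity, valid in every dimension.

\begin{corollary}\label{cor:continuity}
Let $H\leq\Homeo(M)$ be open, and let $\rho_k:\Gamma\to H$ be homomorphisms converging pointwise to $\rho$. For every $\alpha\in\Hb^n(H)$ and every $\ell^1$-cycle $z$ of $\Gamma$ of degree $n$ we have
\[ \langle\rho_k^*\alpha,z\rangle\longrightarrow\langle\rho^*\alpha,z\rangle. \]
\end{corollary}
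\begin{proof}
The $\rho_k$ define a homomorphism $\Gamma\to\cC(H)$ whose composition with $\lambda_H$ is $\rho$. Pull back the equality $\Phi_H\alpha=\lambda_H^*\alpha$ along it and evaluate on $z$. Ultralimits of uniformly bounded functions commute with $\ell^1$-sums, so $\lim_{k\to\omega}\langle\rho_k^*\alpha,z\rangle=\langle\rho^*\alpha,z\rangle$. As $\omega$ was arbitrary, the sequence converges.
\end{proof}

\subsection{Bounded Cohomology of $\Diff^r(\Sigma)$}

\begin{theorem}[Theorem~\ref{INT:main}]\label{thm:main}
Let $H\leq\Homeo(\Sigma)$ be an open subgroup, $1\leq r\leq\infty$ and $D=H\cap\Diff^r(\Sigma)$. Then $\iota^*:\Hb^n(H)\to\Hb^n(D)$ is a bi-Lipschitz isomorphism for all $n\geq0$.
\end{theorem}
\begin{proof}
The group $\Diff^r(\Sigma)$ is admissible and dense, by Corollary~\ref{cor:diff-admissible} and Lemma~\ref{lem:smoothing}. So the previous subsection applies.

By Proposition~\ref{prop:compare} and Lemma~\ref{lem:limit}, the composition $\Phi_D\circ\iota^*$ is injective. Hence so is $\iota^*$.

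Given $\beta\in\Hb^n(D)$, Lemma~\ref{lem:limit} provides $\alpha\in\Hb^n(H)$ with $\lambda_D^*\alpha=\Phi_D\beta$. Using \eqref{eq:section} we get
\[ \beta=\Delta_D^*\Phi_D\beta=\Delta_D^*\lambda_D^*\alpha=\iota^*\alpha, \]
so $\iota^*$ is surjective.

Restriction does not increase the seminorm. For the opposite estimate let $n\geq1$, and consider the bounded operator $(c,b)\mapsto\iota^*c+\delta b$. Here $c$ is a bounded $n$-cocycle on $H$ and $b$ is a bounded $(n-1)$-cochain on $D$. We have just seen that it maps onto the Banach space of bounded $n$-cocycles on $D$. By the open mapping theorem there is a constant $C$ such that every bounded cocycle $c'$ on $D$ is cohomologous to some $\iota^*c$ with $\|c\|\leq C\|c'\|$. Since $\iota^*$ is injective in cohomology, this gives $\|\alpha\|\leq C\|\iota^*\alpha\|$ for all $\alpha\in\Hb^n(H)$.
\end{proof}

The subgroups $\Homeo_0(\Sigma_g)$ and $\Homeo_+(\Sigma_g)$ are open. Their intersections with $\Diff^r(\Sigma_g)$ are $\Diff^r_0(\Sigma_g)$ and $\Diff^r_+(\Sigma_g)$, as the smooth and topological mapping class groups of a surface coincide.

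\subsection{Characteristic Classes}

For $g\geq2$ we have the following commutative diagram, in which the vertical arrows are the comparison maps.
\[
\begin{array}{ccccc}
\Hb^n(\Mod_g)&\longrightarrow&\Hb^n(\Homeo_+(\Sigma_g))&\xrightarrow{\ \cong\ }&\Hb^n(\Diff^r_+(\Sigma_g))\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
\HH^n(\Mod_g)&\xrightarrow{\ \cong\ }&\HH^n(\Homeo_+(\Sigma_g))&\longrightarrow&\HH^n(\Diff^r_+(\Sigma_g))
\end{array}
\]
The upper isomorphism is Theorem~\ref{thm:main} and the lower one is Theorem~\ref{thm:Thurston}.

\begin{proof}[Proof of Corollary~\ref{INT:Bott}]
Suppose that $\alpha\in\Hb^n(\Mod_g)$ has non-zero image in $\HH^n(\Mod_g)$. By the left square, its pullback $\alpha'\in\Hb^n(\Homeo_+(\Sigma_g))$ has non-zero image in ordinary cohomology. So there is a finite real cycle $z$ with
\[ 0<|\langle\alpha',z\rangle|\leq\|\alpha'\|\,\|z\|_1. \]
Thus $\alpha'$ has positive seminorm. By Theorem~\ref{thm:main}, so does its restriction to $\Diff^r_+(\Sigma_g)$.

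The comparison map is multiplicative. A non-zero homogeneous polynomial in $\kappa_1^b,\kappa_3^b,\dots$ of degree at most $(2g-2)/3$ therefore has non-zero image in $\HH^\bullet(\Mod_g)$, and the first part applies to it. For the class $\kappa_i^b$ itself, the bound on the degree reads $g\geq3i+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{INT:unbounded}]
By the right square, every class of $\Diff^r_+(\Sigma_g)$ with a bounded representative is restricted from $\Homeo_+(\Sigma_g)$. Hence it comes from $\Mod_g$.

In the same way, the comparison map of $\Diff^r_0(\Sigma_g)$ factors through $\HH^n(\Homeo_0(\Sigma_g))$. This group vanishes for $n\geq1$ by Theorem~\ref{thm:Thurston}.
\end{proof}

\begin{remark}
Let $r\geq2$, let $i\geq3$ be odd and let $g\geq3i+1$. By Theorem~\ref{thm:Morita}, the class $\kappa_i^b$ vanishes on every finite cycle of $\Diff^r_+(\Sigma_g)$. Nevertheless it has positive seminorm. The smallest example we obtain is $\kappa_3^b\in\Hb^6(\Diff^\infty_+(\Sigma_{10}))$.
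\end{remark}

\section{Conclusion, Outlook and Further Questions}\label{sec:outlook}

In \cite{Andritsch} and \cite{MN}, fat points are used to compute the bounded cohomology of the transformation group itself. For a surface of positive genus no vanishing result of that kind can hold, because of the quasimorphisms of \cite{BHW}. We have seen that the method does apply to the infinitesimal neighbourhood of the identity, and that this is enough to compare different regularities.

Bott's theorem is an obstruction to lifting finite cycles from $\Mod_g$ to the diffeomorphism group. Corollary~\ref{INT:Bott} shows that bounded cohomology does not inherit this obstruction. The corollary only concerns bounded classes which are visible in ordinary cohomology, and we do not know what happens to the others.

\begin{question}
Is the pullback $\Hb^n(\Mod_g)\to\Hb^n(\Homeo_+(\Sigma_g))$ injective for all $n$? By Theorem~\ref{thm:main} it is equivalent to ask this for $\Diff^\infty_+(\Sigma_g)$.
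\end{question}

The Lipschitz constant in Theorem~\ref{thm:main} comes from the open mapping theorem, and our proof gives no value for it.

\begin{question}
Is the restriction map in Theorem~\ref{thm:main} isometric?
\end{question}

Finally, the groups $\Diff^r_+(S^n)$ are boundedly acyclic for $n\geq4$ and $1\leq r\leq\infty$, by a theorem of Zhou \cite{Zhou}. We have not computed the bounded cohomology in the case $n=2$, which is among the questions raised in \cite{MN,FMN}. By Theorem~\ref{thm:main}, the answer is the same in every regularity.

\end{document}
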